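\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[text={150mm,235mm},centering]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\bF}{\mathbb F}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cF}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\St}{St}
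\DeclareMathOperator{\EL}{EL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Fil}{Fil}

\begin{document}
\title[Shafarevich conjecture and residual finiteness]{The Shafarevich conjecture fails for residually finite fundamental groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a smooth complex projective surface whose fundamental group is residually finite and whose universal covering is not holomorphically convex. The surface has no Shafarevich morphism. The proof has two main parts.
\begin{enumerate}[label={\rm(\alph*)}]
\item We find a local system over a finitely presented graded $\bF_p$-algebra $B$ which has infinite monodromy on a connected curve and finite monodromy on each of its components. The Steinberg groups of $B$ are residually finite.
\item We realize such a Steinberg group, up to a finite central subgroup, inside the fundamental group of a compactified configuration space, and we control the quotient.
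\end{enumerate}
\end{abstract}
\maketitle
\tableofcontents

\section{Main results}

\subsection{The Shafarevich conjecture and residual finiteness}
Shafarevich asked whether the universal covering of a smooth projective variety is always holomorphically convex. The answer is positive when the fundamental group is linear over $\bC$ \cite{KR98,Eys04,EKPR12}; see \cite{BBT24} for non-proper varieties. Deng and Yamanoi \cite{DY24} proved the same for surfaces whose fundamental group is linear in positive characteristic. They also constructed the Shafarevich morphism of any representation in positive characteristic.

Without a hypothesis on the group the answer is negative. Bogomolov and Katzarkov \cite{BK98} proposed potential counterexamples related to groups of Burnside type, and actual counterexamples were recently given in \cite{OAI26a,OAI26b}. The surface of \cite{OAI26a} is studied through one infinite quotient of its fundamental group. To our knowledge, none of these fundamental groups is known to be residually finite.

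By Malcev's theorem, finitely generated linear groups are residually finite. Residual finiteness says that the universal covering is approximated by projective varieties, and it is the natural hypothesis under which one might hope to extend the linear theorems. We show that they do not extend, already for surfaces.

\begin{thmx}\label{main}
There is a smooth complex projective surface $Y$ such that
\begin{enumerate}[label={\rm(\alph*)}]
\item $\pi_1(Y)$ is residually finite;
\item $Y$ contains a connected nodal curve $Z$ for which ${\rm Im}[\pi_1(Z)\to\pi_1(Y)]$ is infinite, while ${\rm Im}[\pi_1(Z_o)\to\pi_1(Y)]$ is finite for every irreducible component $Z_o$ of $Z$.
\end{enumerate}
In particular the universal covering of $Y$ is not holomorphically convex, and $Y$ has no Shafarevich morphism.
\end{thmx}

Here a Shafarevich morphism means a morphism which contracts a connected Zariski closed subset if and only if its fundamental group has finite image. The last assertion follows from (b) in the usual way. A connected lift of $Z$ to the universal covering is a closed non-compact union of compact curves, so every holomorphic function is constant on it. Also, a morphism contracting all components of $Z$ contracts $Z$. Since $\pi_1(Y)$ is not large, Theorem \ref{main} says nothing about groups which are both large and residually finite.

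\subsection{Local systems over graded algebras}
Fix a prime $p\ge5$ and put $\bF=\bF_p$. By \cite[Theorem A]{DY24}, a local system over a field of characteristic $p$ has finite monodromy on a connected curve as soon as it has finite monodromy on each normalized component. Our first step shows that this fails over certain graded algebras, which we call \emph{aperiodic} (Definition \ref{def:aperiodic}).

\begin{thmx}\label{main:rep}
There exist an infinite-dimensional, finitely presented, aperiodic graded $\bF$-algebra $B$, a smooth projective surface $X$, a surjection $\varrho:\pi_1(X)\to\EL_8(B)$ and a connected curve $Z_0\subset X$ such that
\begin{enumerate}[label={\rm(\alph*)}]
\item $\pi_1(Z_0)\to\pi_1(X)$ is surjective;
\item $\varrho$ has finite monodromy on the normalization of each component of $Z_0$.
\end{enumerate}
\end{thmx}

\subsection{Steinberg groups and projective groups}
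The group $\EL_8(B)$ is residually finite, but we know nothing about $\ker\varrho$. The second step replaces $X$ by a variety whose whole fundamental group can be described.

\begin{thmx}\label{main:group}
In Theorem \ref{main}, one can take $\pi_1(Y)$ to be a subgroup of finite index in a group $N$ with normal subgroups $N_0\subset N_1$ such that
\begin{enumerate}[label={\rm(\alph*)}]
\item $N_0$ is the quotient of a Steinberg group $\St_m(B)$, $m\geq 5$, by a finite central subgroup;
\item $N_1/N_0$ is a finitely generated abelian group;
\item $N/N_1$ is the fundamental group of a compact orbifold curve.
\end{enumerate}
\end{thmx}

The new variety compactifies a space of finite configurations on curves mapping to $X$. The surface braid group acts on the homology of double coverings with coefficients in $\varrho$. In characteristic $p$ the local monodromies at infinity have finite order, so compactifying imposes many relations on the braid group. Collisions of points give the Steinberg relations. The key point is that the defining relations of $B$ can also be imposed, by a single degeneration of the curve (Propositions \ref{prop:ring} and \ref{prop:tail}).

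\subsection{Structure of the paper}
In \S\ref{sec:alg} we construct an aperiodic algebra and study the Steinberg groups of such algebras. Theorem \ref{main:rep} is proved in \S\ref{sec:rep}. We define $N$ in \S\ref{sec:conf}, establish the Steinberg relations in \S\ref{sec:st}, and prove Theorems \ref{main} and \ref{main:group} in \S\ref{sec:proof}.

Several ideas come from earlier work. The use of phases of long words to prove residual finiteness of a Steinberg group is due to \cite{OAI26d}, which treats the algebra of \cite{OAI26c}. We need a statement which survives additional relations, and we prove it from scratch. Our aperiodic algebra is built by the fixed-point method of \cite{DRS12}. Imposing invariance under a deep subgroup of the monodromy group through a weighted Golod--Shafarevich inequality is the method of \cite{OAI26a}. The passage from finite local monodromy to a projective variety goes back to \cite{BK98}.

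\subsection*{Convention and notation}
\begin{itemize}
\item A \emph{graded algebra} is an associative $\bF$-algebra $B=\bigoplus_{j\ge0}B_j$ with $B_0=\bF$, generated by the finite-dimensional space $B_1$.
\item $\EL_m(B)$ is the group generated by the elementary matrices, $\St_m(B)$ is the Steinberg group, with generators $x_{ij}(a)$, and $[g,h]=ghg^{-1}h^{-1}$.
\item $T_c$ is the Dehn twist about a simple closed curve $c$.
\item Nodal curves have smooth components. Any connected projective curve has a \emph{nodal model}, that is, a map from a connected nodal curve which is surjective on $\pi_1$. To obtain one, normalize and join the branches at each singular point by a contracted $\bP^1$.
\end{itemize}

\section{Algebraic preliminaries}\label{sec:alg}

\subsection{Aperiodic algebras}
\begin{dfn}\label{def:aperiodic}
A graded algebra $B$ \emph{has phases modulo $d$} if there are $k\ge1$ and decompositions $B_j=\bigoplus_{i\in\bZ/d}B_j(i)$, for $j\ge k$, with
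\[
B_j(i)B_1\subset B_{j+1}(i),\qquad B_1B_j(i)\subset B_{j+1}(i-1).
\]
It is \emph{aperiodic} if this holds for arbitrarily large $d$ prime to $p$.
\end{dfn}

An element of $B_j(i)$ has \emph{left phase} $i$ and \emph{right phase} $i+j$. A product $ab$ of such elements vanishes unless the right phase of $a$ is the left phase of $b$. Let $e_i$ be the minimal idempotents of $\bF^{\bZ/d}$. They act on $B_{\ge k}$ on the left and on the right, as the projections to the corresponding phases. We have $e_i(ab)=(e_ia)b$, $(ae_i)b=a(e_ib)$ and $(ab)e_i=a(be_i)$.

\begin{proposition}\label{prop:T}
There is an infinite-dimensional, finitely presented, aperiodic graded algebra $T$.
\end{proposition}
\begin{proof}
Let $\cR$ be a relation between pairs of letters of the alphabet $\{0,1\}^b$. A \emph{move} replaces two adjacent letters of a word by a related pair, in either direction. A letter is \emph{dead} if its first bit is $1$. A word is \emph{live} if no sequence of moves leads from it to a word containing a dead letter. Factors of live words are live. We \emph{forbid} a pair by relating it to a pair of dead letters, and we forbid a letter by forbidding all pairs containing it.

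Let $T$ be generated by the letters, with related pairs identified and dead letters set to zero. The classes of live words form a basis of $T$. We shall choose $\cR$ so that it simulates itself.

\medskip\noindent{\it Step 1: simulation.}
Let $L>b$. A string of $L$ bits \emph{spells} the letter formed by its first $b$ bits. Suppose that $\psi(u,v,w)$ is a conjunction of clauses with three literals, where $u,v,w\in\{0,1\}^{2L}$. Suppose also that $\psi(u,v,\cdot)$ is satisfiable exactly when $u$ and $v$ spell $\cR$-related pairs. We define a new system $\cR'$, whose letters we call cells.

Each cell has a position in $\{1,\dots,L\}$, which increases by one modulo $L$ from each cell to the next. Consecutive cells in positions $1,\dots,L$ form a \emph{block}. An \emph{idle} cell carries one bit. An \emph{active} cell carries an index $j\le2L$, congruent to its position, and three bits $u_j,v_j,w_j$. Active cells occur in \emph{zones} with consecutive indices starting at $1$. Each zone has exactly one \emph{head}, which selects one of the two tracks $u,v$. A head is either \emph{writing} or \emph{checking}. A writing head stands on the last cell of its zone. A checking head has a zone of $2L$ cells, and carries a time and a register of three bits.

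Each active cell also records whether it is to the left of, under, or to the right of the head. The format just described can then be enforced by forbidding pairs. The \emph{value} of a cell is its bit if it is idle, and its bit on the selected track if it is active.

A checking head follows a fixed list of instructions, indexed by its time, starting at the cell $2L$; its location is prescribed by its time. For each clause it sweeps the zone, adding the three relevant bits to its register modulo $2$. It then tests the clause, and sweeps again to clear the register. The moves are the following, together with their inverses.
\begin{enumerate}[label=(\arabic*)]
\item An idle cell in position $1$ becomes a zone with a writing head, or a writing head of index $<2L$ extends its zone to the next cell if that cell is idle. The new bits are arbitrary, except that the value is preserved.
\item A writing head of index $2L$ becomes a checking head at time $0$ with zero register.
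\item A checking head executes one instruction. It can pass a test only if its register satisfies the clause.
\item A checking head which has finished the list selects the other track.
\end{enumerate}
We forbid an idle cell in position $1$ with bit $1$. We also forbid a checking head at time $0$ with nonzero register, and a checking head just after a test which its register fails.

Two facts follow. First, \emph{a sequence of idle blocks which spells a live word is live}. Indeed, every zone which can appear from it can be built from idle cells by forward moves (1)--(3). So no forbidden head appears. The values change only at a move (4), and then the spelled word changes by an $\cR$-move.

Second, let $\omega$ be a live word of $\cR'$. Let $\omega^\circ$ be the word spelled by the values of the blocks at distance at least $2L$ from both ends. \emph{Then $\omega^\circ$ is live}. Indeed, each zone meeting these blocks can be run backwards until its cells are idle, since $\omega$ is live. After that every $\cR$-move can be simulated. The same argument shows that such a zone satisfies $\psi$ whenever move (4) applies to it. Thus a move on $\omega$ either fixes $\omega^\circ$, or changes it by an $\cR$-move, or changes only its first or last letter.

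\medskip\noindent{\it Step 2: a fixed point.}
Let $L$ be a power of $2$ and $b=(\log_2L)^2$. A program $\mathsf P$ defines the relation $\cR$ consisting of the quadruples of letters which it accepts, given $L$ in binary, within $L^{1/10}$ steps. For large $L$, the Cook--Levin tableau gives a formula $\psi$ as above with at most $L$ clauses. Each clause is computable from its number in time polynomial in $\log L$.

A cell of $\cR'$ needs $O(\log L)$ bits. We encode cells as letters of $\{0,1\}^b$ with first bit $0$, and forbid all other letters. Then $\cR'$ is decided in time polynomial in $\log L$ by a program computable from the text of $\mathsf P$; this program does not run $\mathsf P$. By Kleene's recursion theorem, used as in \cite{DRS12}, we may choose $\mathsf P$ so that it decides its own $\cR'$ in time polynomial in $\log L$. For large $L$ this time is less than $L^{1/10}$, and so $\cR'=\cR$.

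\medskip\noindent{\it Step 3: phases.}
A single letter which is not dead is live. By the first fact there are live words of length $L^j$ for all $j$, so $T$ is infinite-dimensional.

We construct functions $\phi_j$ with values in $\bZ/L^j$ on sufficiently long live words. They will be invariant under moves, unchanged by deleting the last letter, and increased by $1$ on deleting the first. Put $\phi_0=0$ and
\[
\phi_{j+1}(\omega)=L\phi_j(\omega^\circ)-\#\{\text{cells before the first block used in }\omega^\circ\}.
\]
The deletion rules show that $\phi_j$ does not depend on the first or last letter of a long live word. By the second fact, $\phi_{j+1}$ is therefore invariant under moves. It satisfies the deletion rules by construction. So $T$ has phases modulo every $L^j$.
\end{proof}

For a graded algebra $T'$, the Segre product is $T'\circ T=\bigoplus_jT'_j\otimes T_j$. It inherits the phases of $T$, and is infinite-dimensional if $T'$ is. It is finitely presented if $T'$ is: its relations are the relations of either factor, tensored with all words of the same length in the other.

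\subsection{Steinberg groups of aperiodic algebras}
\begin{thm}\label{thm:St}
Let $B$ be a finitely presented aperiodic graded algebra and $m\ge5$. Then the kernel of $\St_m(B)\to\EL_m(B)$ is central and maps isomorphically to $K_2(B)$, which is a $p$-primary torsion group. Moreover $\St_m(B)$ is residually finite.
\end{thm}
\begin{proof}
\noindent{\it Step 1: $B$ has stable rank at most $2$.}
Let $b_1a_1+b_2a_2+b_3a_3=1$. After adding $a_3$ to $a_1$ or exchanging $a_1,a_2$ if necessary, and scaling, we have $a_1=1-a$ with $a\in B_{\ge1}$. Let $D\ge 1$ bound the degrees of all these elements. Take phases modulo $d\ge3D$, and put
\[
J_1=\bigoplus_{1\le i\le D}B_{\ge k}e_i,\qquad J_2=\bigoplus_{2D<i\le3D}B_{\ge k}e_i,\qquad e=\sum_{2D<i\le3D}e_i .
\]
Modulo $Ba_1$ we may replace any $u$ by $ua$, which advances right phases by between $1$ and $D$. Start from $1$ and expand each homogeneous term until it lies in $J_1$. This gives $y\in J_1$ with $1-y\in Ba_1$. In the same way we get $y'\in J_2$ with $1-y'\in Ba_1$.

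Put $y_1=e\big((1-a_2)y\big)\in J_1$ and $c=y_1b_3$. Let $v$ be the generator of the left module $B/(Ba_1+B(a_2+ca_3))$. For $u\in J_1$ we have $ub_2c=0$. Hence $ub_2a_2v=0$ and $uv=ub_3a_3v$. In particular $ca_3v=y_1v$. For $u\in J_2$ we obtain
\[
0=u(a_2+ca_3)v=ua_2v+u(1-a_2)yv=uv .
\]
So $v=y'v=0$, as required.

By stability for $K_2$ \cite{vdK76,ST76}, the kernel of $\St_m(B)\to\EL_m(B)$ maps isomorphically to $K_2(B)$ for $m\geq4$. It is therefore central. The groups $\St_m(B/B_{\ge j})$ are finite. It remains to show that $K_2(B)$ is $p$-primary torsion and is detected by these truncations.

\medskip\noindent{\it Step 2: transfer.}
Let $w\in K_2(B)$, and let $h:B\to B[t]$ send a homogeneous $a$ to $at^{\deg a}$. Since $K_2(\bF)=0$, we have $h_*w\in NK_2(B)$, and its value at $t=1$ is $w$. The group $NK_2(B)$ is $p$-primary torsion \cite{Wei81}, hence so is $K_2(B)$.

Each element of $NK_2(B)$ is killed by the transfer along $B[t^d]\subset B[t]$ for all large $d$ \cite{Sti82,Gru08}. Put $t^d=1$. We find $\varphi_*w=0$, where
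\[
\varphi:B\to S:=M_d(B),\qquad \varphi(a)=a\otimes\sigma^{\deg a},
\]
and $\sigma$ is a cyclic permutation matrix. Choose such a $d$, prime to $p$, for which $B$ has phases. Suppose that $w$ dies in every $K_2(B/B_{\ge j})$. We shall prove that $\varphi_*w=dw$, which gives $w=0$.

Let $J=M_d(B_{\ge k})$. It is a bimodule over $\mathcal E=\bF^{\bZ/d}\otimes M_d(\bF)$. The unit $U=\sum e_i\otimes\sigma^{-i}$ satisfies $\varphi(a)=UaU^{-1}$ for $a\in B_{\ge k}$.

For any $k'$, the element $w$ lies in the normal closure of the $x_{ij}(B_{\ge2k'})$ in the stable Steinberg group. We have $gx_{ij}(ab)g^{-1}=[gx_{il}(a)g^{-1},gx_{lj}(b)g^{-1}]$, and we can take an index $l$ not occurring in $g$. It follows that $w=\prod_\nu x_{i_\nu j_\nu}(a_\nu)$ with all $a_\nu\in B_{\ge k'}$. For a column $c\in\mathcal E^2$ and a row $r\in\mathcal E^2$ with $rc=1$, put
\[
w(c,r)=\prod_\nu x_{i_\nu j_\nu}(ca_\nu r)\in K_2(M_2(S))=K_2(B).
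\]
\begin{claim}\label{claim:cr}
For large $k'$, $w(c,r)$ is unchanged when one of $c,r$ is changed and the other is fixed.
\end{claim}
The claim finishes the proof, since it gives
\[
dw=w\big(\tbinom10,(1,0)\big)=w\big(\tbinom1U,(1,0)\big)=w\big(\tbinom1U,(0,U^{-1})\big)=w\big(\tbinom0U,(0,U^{-1})\big)=\varphi_*w .
\]

\medskip\noindent{\it Step 3: proof of Claim \ref{claim:cr}.}
By symmetry we only treat the replacement of $r$ by $r+s$, where $sc=0$. For $a\in J$ put $X_{ij}(a)=x_{ij}(car)$ and $Y_{ij}(a)=x_{ij}(cas)$. For arbitrary $i,j$, possibly equal, and $l\ne i,j$, put
\[
Y^l_{ij}(a,b)=[X_{il}(a),Y_{lj}(b)] .
\]
This is $Y_{ij}(ab)$ if $i\neq j$. Let $l'\notin\{i,j,l\}$. Since $sc=0$, the element $Y^l_{ij}(a,b)$ commutes with all $Y_{l'j'}(\cdot)$, and with all $X_{i'l'}(\cdot)$ for $i'\ne l$. The identity $[x,[z,y]]=[[x,z],zyz^{-1}]$, valid when $x$ and $y$ commute, gives
\[
Y^{l'}_{ij}(a,a'b)=Y^l_{ij}(aa',b).
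\]
Hence for $a,b\in J^2$ the elements $Y^l_{ij}(a,b)$ do not depend on $l$, commute with one another, and are additive in $a$ and in $b$. So each $Y_{ij}^l$ defines a homomorphism on $J^2\otimes_JJ^2$.

The multiplication $J^2\otimes_JJ^2\to S$ is bijective in large degrees. Its inverse cuts a long monomial into two pieces of length at least $2k$. Any two cuts give the same tensor, as one sees by comparing them with a third cut far from both. The relations of $B$ have bounded degree, so each of them can be avoided by the cut.

For large $k'$ we thus obtain an additive map $\mu\mapsto Y(\mu)$ on finite matrices over $S_{\ge k'}$, which extends the $Y_{ij}$. Computing with an unused index $l$ gives
\[
X_{ij}(a)Y(\mu)X_{ij}(a)^{-1}=Y\big((1+aE_{ij})\mu\big).
\]
Therefore $w(c,r+s)=Y(\mu)\,w(c,r)$, where $\mu=\prod_\nu(1+a_\nu E_{i_\nu j_\nu})-1=0$.
\end{proof}

\section{Construction of the representation}\label{sec:rep}

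\subsection{Proof of Theorem \ref{main:rep}}
We use the weighted Golod--Shafarevich criterion \cite[\S4]{Ers12}. Give the generators $x$ of a finitely generated free algebra positive degrees $D(x)$, and let $D(r)$ be the least degree of a monomial of a relation $r$. If
\begin{equation}\label{eq:GS}
1-\sum_xt^{D(x)}+\sum_rt^{D(r)}<0\quad\text{for some }t\in(0,1),
\end{equation}
then the quotient algebra is infinite-dimensional. Let $T$ be as in Proposition \ref{prop:T}, with generating set $\mathcal A$ of cardinality $q$.

\medskip\noindent{\it Step 1: a family of punctured lines.}
Let $C=\bC\setminus\{z_1,\dots,z_r\}$. Consider $U=\{(x,y)\in C^2: x\ne y\}$ as a fibration over the $x$-line, with the section given by a tangential base point at $y=\infty$. Take the base point $x_0$ in a small disc $\Delta$ around $z_r$. The fibre group is
\[
F=\Phi*\langle\mu\rangle,\qquad\Phi=\pi_1(C\setminus\Delta)=\Phi_1*\langle a\rangle .
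\]
Here $\mu$ is a meridian of $x_0$, $a$ is the boundary of $\Delta$, and $\Phi_1$ is free of rank $r-1$. The retraction $F\to\Phi\simeq\pi_1(C)$ is invariant under monodromy.

Take $r$ large, and choose $\theta:\Phi\to\SL_8(\bF)$ which is surjective on $\Phi_1$ and kills $a$. Let $\Phi_0=\ker\theta$, a free group of rank $c$. Let $M\simeq\Phi_0$ be the corresponding subgroup of the fundamental group of the base.

Let $\mathfrak a$ and $\mathfrak b$ be the kernels of the maps from $\bF[F]$ to $\bF[\SL_8(\bF)]$ and to $\bF[\Phi]$. Let $\Fil^\bullet$ be the multiplicative filtration in which $\mathfrak a$ has weight $1$ and $\mathfrak b$ has weight $2$. An element $m\in M$ acts trivially modulo $\mathfrak b$, and it conjugates $\mu$ by an element of $1+\mathfrak a$. Hence $(m-1)\mathfrak b\subset\mathfrak a\mathfrak b+\mathfrak b\mathfrak a$, and so
\begin{equation}\label{eq:raise}
(m-1)\Fil^s\subset\Fil^{s+1}.
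\end{equation}

\medskip\noindent{\it Step 2: a representation over a free algebra.}
Let $\cP_e$ be the space of functions $\Phi_1\backslash\Phi\to\bF$ killed by the $(e+1)$-st power of the augmentation ideal of $\Phi_0$, acting by right translation. It is stable under $\Phi$, and $\cP_e\cP_{e'}\subset\cP_{e+e'}$. We have $\Phi_1\backslash\Phi=(\Phi_1\cap\Phi_0)\backslash\Phi_0$, and $\Phi_1\cap\Phi_0$ is a proper free factor of $\Phi_0$. The Magnus coefficients of words beginning with a generator outside this factor show that $\dim\cP_e/\cP_{e-1}\ge c^{e-1}$.

Let $\mathcal X$ be an alphabet with $\lfloor c^{e-1}/q\rfloor$ letters of \emph{weight} $w(x)=e+2$ for each $1\le e\le e_0$. Fix $\delta$ with $c^\delta\ge2q$, and put $D(x)=w(x)+\delta$. Choose $t<1/c$ close to $1/c$, and then $e_0$ large, so that
\begin{equation}\label{eq:many}
\sum_{x\in\mathcal X}t^{D(x)}>2 .
\end{equation}
Let $\cF$ be the free algebra on $\mathcal X\times\mathcal A$. A generator $b=(x,\mathsf a)$ has weight $w(b)=w(x)$. Choose linearly independent functions $f_b\in\cP_{w(b)-2}$. Let $F$ act on functions $\psi:\Phi\to\cF^8$ by
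\[
(g\psi)(h)=\theta(g)\psi(hg)\quad(g\in\Phi),\qquad(\mu\psi)(h)=\Big(1+E_{12}\sum_bf_b(h)\,b\Big)\psi(h).
\]
For $u\in\bF[F]$, let $\rho(u)\in M_8(\cF)$ be the matrix of $v\mapsto(uv)(1)$ on constant functions $v$.

Give level $w-e$ to the product of a function in $\cP_e$ with a monomial of weight $w$. Then $\mathfrak a$ raises the level by at least $1$, and $\mathfrak b$ by at least $2$. Thus
\begin{equation}\label{eq:weight}
\text{the entries of }\rho(\Fil^s)\text{ involve only monomials of weight }\ge s .
\end{equation}

The $f_b$ are left invariant under a subgroup $\Phi'\supset\Phi_1$ of finite index in $\Phi$. Let $F'\subset F$ be its inverse image. It is stable under monodromy, and $\rho$ is a homomorphism on $F'$. We have $\rho=\theta$ on $\Phi'$. For $g\in\Phi$,
\[
\rho(g\mu g^{-1})=\theta(g)\Big(1+E_{12}\sum_bf_b(g)\,b\Big)\theta(g)^{-1}.
\]
Since the $f_b$ are independent, $\rho(F')=\EL_8(\cF)$. Since $\theta(a)=1$, we also have
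\begin{equation}\label{eq:pieces}
\rho(\Phi')=\SL_8(\bF),\qquad\rho\big(F'\cap g\langle a,\mu\rangle g^{-1}\big)\subset\theta(g)(1+E_{12}\cF_1)\theta(g)^{-1},
\end{equation}
where $\cF_1$ is the span of the generators. Both groups are finite.

\medskip\noindent{\it Step 3: relations.}
Write an element of $\cF$ without constant term as $\sum_\omega r_\omega\otimes\omega$. Here $\omega$ runs over words in $\mathcal A$, and $r_\omega\in\bF\langle\mathcal X\rangle$ is homogeneous of length $|\omega|$. To \emph{impose} this element is to take all the $r_\omega$ as relations. If its monomials have weight at least $s$, the contribution to \eqref{eq:GS} is at most $\sum_{j\ge1}q^jt^{s+\delta j}\le t^s$.

Let $m_1,\dots,m_c$ be a basis of $M$, and let $I_M$ be the augmentation ideal of $\bF[M]$. Impose the entries of $\rho(uf)$, where $f$ runs over a finite generating set of $F'$ and $u$ runs over the monomials of length at least $s$ in the operators $m_i-1$. By \eqref{eq:raise} and \eqref{eq:weight}, the total contribution is $O\big(\sum_{j\ge s}(ct)^j\big)$. Fix $s$ so that it is less than $1/2$.

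The subgroup $M_s=M\cap(1+I_M^s)$ has finite index in $M$. Let $m\in M_s$. Then $m-1$ is a combination of the monomials $u$, modulo arbitrarily high powers of $I_M$. By \eqref{eq:weight}, these high powers do not affect words of a given length. So our relations imply $\rho(m(f))=\rho(f)$. Modulo these relations, $\rho$ extends to $F'\rtimes M_s$, trivially on $M_s$.

Let $U'\to U$ be the finite covering with group $F'\rtimes M_s$. Let $\overline U$ be the blow-up of $\bP^1\times\bP^1$ at the points $(z_i,z_i)$ and $(\infty,\infty)$. Choose a simple normal crossing compactification $\overline{U'}$ over $\overline U$. Each of its finitely many boundary meridians is represented by some $\rho(f)$, $f\in F'$. Impose the entries of
\[
\rho(f)^{|\SL_8(\bF)|p^j}-1=\big(\rho(f)^{|\SL_8(\bF)|}-1\big)^{p^j}
\]
for all of them, with $j$ so large that the contribution is less than $1/2$. By \eqref{eq:many}, inequality \eqref{eq:GS} holds.

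Since $F'$ and $M_s$ are finitely generated, finitely many of these relations suffice for the invariance and for the finite order of the meridians. They define an infinite-dimensional graded algebra $T'$. Put $B=T'\circ T$. We obtain a surjection $\pi_1(U')\to\EL_8(B)$ under which all boundary meridians have order dividing some integer $\nu$.

\medskip\noindent{\it Step 4: the surface.}
Let $X\to\overline{U'}$ be a Kawamata covering \cite{Kaw81} with ramification index $\nu$ along the boundary. It is a smooth Kummer covering. Its Galois group is generated by inertia groups of auxiliary divisors, which meet $U'$. So it has no nontrivial intermediate covering which is \'etale over $U'$. The representation therefore remains surjective after pull-back, and it extends to $\varrho:\pi_1(X)\to\EL_8(B)$.

The surface $\overline{U'}$ fibres over the compactified covering of $C$ defined by $M_s$. Take the fibre over the cusp above $z_r$ which is next to the base point. Take also the section above $y=\infty$ through the base point. Let $Z_0\subset X$ be the inverse image of their union. It is the support of a big and nef divisor. So it is connected, and $\pi_1(Z_0)\to\pi_1(X)$ is surjective \cite[\S2]{Nor83}.

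The fibre of $\overline U$ over $z_r$ has two components. Their punctured tubular neighbourhoods have groups $\Phi\times\bZ$ and $\langle a,\mu\rangle\times\bZ$, where $\bZ$ is generated by the meridian. By \eqref{eq:pieces} and the equality $F=F'\Phi$, their inverse images near the chosen fibre have finite monodromy. The group of a punctured neighbourhood of the section is generated by $M_s$ and an element of $\Phi'$, so its image is finite too. The monodromy of each normalized component of $Z_0$ is conjugate into one of these finite groups. \qed

\subsection{The relations of $B$ are carried by a curve}
Put $A=M_8(B)$. The map $g\mapsto(\varrho(g),\varrho(g)^{-1})$ defines a homomorphism
\[
\Psi:\bF[\pi_1(X)]\to A\times A^{\op}.
\]
It takes the involution $g\mapsto g^{-1}$ to the exchange of the two factors. Let $\mathcal U\subset\EL_8(B)$ be the abelian group generated by the $1+bE_{ij}$ with $i\in\{1,2\}$ and $j\in\{3,4\}$. Put $\Gamma=\varrho^{-1}(\pm\mathcal U)$, and let $\chi:\Gamma\to\{\pm1\}$ be the sign. For a group $\Gamma'$ mapping to $\Gamma$, let $I(\Gamma')$ be the span of the elements $\chi(g)g-1$, $g\in\Gamma'$.

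\begin{proposition}\label{prop:ring}
The map $\Psi$ is surjective. There is a connected nodal curve $Z\to X$ such that $\pi_1(Z)$ maps to $\Gamma$ and $I(\pi_1(Z))^2$ generates the ideal $\ker\Psi$.
\end{proposition}
\begin{proof}
Clearly $\Psi$ factors through $R=\bF[\pi_1(X)]/(I(\Gamma)^2)$. We first show that $R\simeq A\times A^{\op}$.

The group $\mathcal U$ normally generates $\EL_8(B)$, which contains $-1$. So $I(\Gamma)$ generates the unit ideal. Let $K=\varrho^{-1}(\pm1)$. This is a normal subgroup, so in $R$ we have
\[
I(K)\subset I(K)\,R\,I(\Gamma)\,R=R\,I(K)I(\Gamma)\,R=0 .
\]
Thus $R$ is a quotient of $\bF[\EL_8(B)]$ in which the matrix $-1$ equals the scalar $-1$.

Let $\xi_{ij}(a)\in R$ be the class of the group element $1+aE_{ij}$, minus $1$. Conjugating $\mathcal U$, we get $\xi_{ij}(a)\xi_{kl}(b)=0$ whenever $\{i,k\}\cap\{j,l\}=\emptyset$. Hence $\xi_{ij}$ is additive. For distinct indices we obtain
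\begin{gather*}
\xi_{il}(ab)=\xi_{ij}(a)\xi_{jl}(b)-\xi_{jl}(b)\xi_{ij}(a),\\
\xi_{ij}(a)\xi_{jl}(bc)=\xi_{ij}(a)\xi_{jk}(b)\xi_{kl}(c)=\xi_{ik}(ab)\xi_{kl}(c).
\end{gather*}
So for $i\ne l$ the element $\eta_{il}(a)=\xi_{ij}(a)\xi_{jl}(1)$ does not depend on $j$. Choosing unused middle indices, we find $\eta_{il}(a)\eta_{i'l'}(b)=0$ for $l\ne i'$, and $\eta_{il}(a)\eta_{ll'}(b)=\eta_{il'}(ab)$ for $i\ne l'$. These are the relations of matrix units, so $aE_{il}\mapsto\eta_{il}(a)$ extends to a non-unital homomorphism $A\to R$.

In the same way, $\eta'_{il}(a)=\xi_{jl}(1)\xi_{ij}(a)$ defines a homomorphism $A^{\op}\to R$, and the two images annihilate each other. Their sum contains all $\xi_{il}=\eta_{il}-\eta'_{il}$. It therefore contains the image of the augmentation ideal, and in particular $-2$. We have found a surjection $A\times A^{\op}\to R$ whose composite with $\Psi$ is the identity.

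The algebra $A\times A^{\op}$ is finitely presented. Hence $\ker\Psi$ is generated by $I(\Gamma')^2$ for some finitely generated $\Gamma'\subset\Gamma$. Consider the covering of $Z_0$ defined by $\Gamma$. By Theorem \ref{main:rep}, its fundamental group surjects onto $\Gamma$ and its irreducible components are compact. Take a connected finite union of components which carries generators of $\Gamma'$, and let $Z$ be a nodal model of it.
\end{proof}

\section{A configuration space and its compactification}\label{sec:conf}

\subsection{Two degenerations}
Let $Z$ be as in Proposition \ref{prop:ring}, and let $Z^\natural$ be a nodal model of $Z_0$.

\begin{proposition}\label{prop:tail}
There are a smooth projective surface $X'$, a morphism $X'\to X$ inducing an isomorphism on $\pi_1$, and a very ample linear system $|H|$ on $X'$ with two members $\Sigma_0,\Sigma_1$ as follows.
\begin{enumerate}[label={\rm(\alph*)}]
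\item Let $\Sigma_t$ be a general one-parameter smoothing of $\Sigma_0$. It contains a connected subsurface $\cT$ with a single boundary circle $e$, such that $\pi_1(\cT)$ and $\pi_1(Z)$ have the same image in $\pi_1(X)$. The complement of $\cT$ specializes to a reduced component of $\Sigma_0$. A power of the monodromy is a multitwist
\begin{equation}\label{eq:kappa}
\kappa=T_e^{\,u}\,T_{e'}^{\,u'}\prod_cT_c^{\,pu_c},\qquad u+u'\not\equiv0\pmod p .
\end{equation}
Each of these curves lies in $\cT$ and in a small ball of $X'$. The curves $e$ and $e'$ together bound a subsurface which lies in such a ball.
\item $\Sigma_1$ is nodal and contains $Z^\natural$.
\end{enumerate}
\end{proposition}
\begin{proof}
Attach a rational curve $Z_1$ to a smooth point of $Z$, and map it to a point of $X$. Embed the curve $Z^+=(Z\cup Z_1)\sqcup Z^\natural$ in $X\times\bP^3\times\bP^4$. We take the last coordinate to contract $Z$ to a point $o$, to map $Z_1$ isomorphically to a line, and to embed $Z^\natural$ away from this line.

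Let $X'$ be a general complete intersection surface of large degree containing $Z^+$. It is smooth \cite{KA79}, and $\pi_1(X')=\pi_1(X)$ by the Lefschetz theorem. Let $f:X'\to\bP^4$ be the projection. Containing a curve not in $Z^+$ imposes a number of conditions which tends to infinity with the degree. A dimension count then shows that $f$ contracts only $Z$. There are seven equations, so the inverse image of the line is $Z\cup Z_1$. Also, $f$ is an immersion at a general point $x_1\in Z_1$.

Choose a divisor $D=\sum k_jZ_j$, supported on all components of $Z\cup Z_1$, with $k_j\equiv1\pmod p$. If the $k_j>0$ decrease fast enough with the distance from $Z_1$ in the dual graph, then $D\cdot Z_j>0$ for all $Z_j\subset Z$. So $D$ is $f$-ample. After multiplying by a large integer congruent to $1$ modulo $p$, both $D$ and $D-Z^\natural$ are $f$-very ample. Let $\ell$ be a large power of $p$, and put $H=f^*\mathcal O(\ell)+D$. Then $H$ and $H-Z^\natural$ are very ample, which gives (b).

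Let $R$ be the inverse image of a general hypersurface of degree $\ell$ which meets the line only at $f(x_1)$. It is smooth and disjoint from $Z$, and it meets $Z_1$ only at $x_1$, with contact of order $\ell$. Put $\Sigma_0=R+D$. Near $x_1$ the smoothing is given, up to a unit, by
\[
y^{k_1}(y-x^\ell)=t .
\]
After $\ell$ blow-ups, the last exceptional curve has multiplicity $\ell(k_1+1)$ and meets $R$ and $Z_1$ transversally. The other exceptional curves form a chain which contributes only discs to $\Sigma_t$.

Recall that a crossing $x^ay^b=t$ gives $\gcd(a,b)$ annuli in $\Sigma_t$. If $\nu$ is divisible by the multiplicities, the $\nu$-th power of the monodromy twists each of them $\nu/{\rm lcm}(a,b)$ times. So we get one curve $e$ on the side of $R$ and, as $\gcd(\ell(k_1+1),k_1)=1$, one curve $e'$ on the side of $Z_1$. Take $\nu=\ell\nu'$ with $\nu'=(k_1+1)\prod k_j$, which is prime to $p$. The exponents at the nodes of $D$ are divisible by $p$, while
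\[
u+u'=\frac{\nu'}{k_1+1}+\frac{\nu'}{k_1(k_1+1)}=\frac{\nu'}{k_1}
\]
is not. At a base point of the smoothing on $Z_j$ the equation is $y^{k_j}=tx$, which contributes a disc. This proves \eqref{eq:kappa}.

Let $\cT$ be the side of $e$ which lies near $Z\cup Z_1$. Each $Z_j$ contains a base point, since $H$ is ample. So the part of $\cT$ over $Z_j$ is a connected cyclic covering with a point of total ramification. There is an annulus over each node. Hence $\pi_1(\cT)\to\pi_1(Z\cup Z_1)$ is surjective.
\end{proof}

\subsection{The group $N$}
Consider the smooth projective variety of pairs $(\Sigma,z)$ with $z\in\Sigma\in|H|$. Choose general points of $R\subset\Sigma_0$ and of $\Sigma_1\setminus Z^\natural$. This gives two pairs $s_0,s_1$. Let $S$ be a general complete intersection curve of large degree through $s_0$ and $s_1$, and let $S^\circ\subset S$ be the locus of smooth curves.

The group $\pi_1(S^\circ)$ surjects onto the fundamental group of the space of all smooth pairs \cite[Part II, \S1.2]{GM88}. Also, $S$ crosses the discriminant transversally at a general point. By Lefschetz theory, the vanishing cycles of such crossings, taken along all paths in $S^\circ$, normally generate the kernel of the surjection $\pi_1(\Sigma)\to\pi_1(X')$.

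Let $n$ be a sufficiently large odd multiple of $9$. Let $W$ be the smooth quasi-projective variety of triples $(s,P,\eps)$, where
\begin{itemize}
\item $s=(\Sigma,z)\in S^\circ$, and $P\subset\Sigma^\circ:=\Sigma\setminus\{z\}$ is a set of $n$ points;
\item $\eps:\pi_1(\Sigma^\circ\setminus P)\to\{\pm1\}$ equals $-1$ around $z$ and around each point of $P$.
\end{itemize}
The fibres of $W\to S^\circ$ are connected, since moving a point along a loop changes $\eps$ by the dual class. Their fundamental group is the stabilizer of $\eps$ in the braid group of $\Sigma^\circ$.

Regard $\varrho$ as a local system of free right $A$-modules of rank one on $X'$, and put
\[
V=H_1(\Sigma^\circ\setminus P;\,\eps\otimes\varrho).
\]
The circles around the punctures are acyclic for these coefficients, so $V$ is also the locally finite homology. It is free over $A$, with a basis given by the edges of any spine of $\Sigma^\circ$ with vertex set $P$. The other homology groups vanish. The local system $\eps$ is determined up to the automorphism $-1$, so we obtain a representation
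\[
\tau:\pi_1(W)\to\GL(V)/\{\pm1\}=\GL_m(B)/\{\pm1\}.
\]

Let $c\subset\Sigma^\circ\setminus P$ be a simple closed curve which is null-homotopic in $X'$. If $\eps(c)=-1$, then $V$ is spanned by cycles avoiding $c$, so $T_c^2$ acts trivially. If $\eps(c)=1$, then $T_c$ acts by the Picard--Lefschetz formula
\begin{equation}\label{eq:PL}
v\mapsto v+[c]\langle[c],v\rangle ,
\end{equation}
so $T_c^p$ acts trivially. A half twist acts as a transvection, so its $p$-th power acts trivially too.

Call an element of $\pi_1(W)$ a \emph{boundary loop} if it is conjugate to the loop of a holomorphic punctured disc in $W$ which extends to a compactification. By semistable reduction, a power of any boundary loop is a multitwist about curves which are null-homotopic in $X'$. So boundary loops have finite order under $\tau$.

\begin{dfn}
Let $N$ be the quotient of $\pi_1(W)$ by the subgroup generated by the boundary loops which lie in $\ker\tau$. Let $N_1\subset N$ be the image of the fundamental group of a fibre of $W\to S^\circ$. Let $N_0\subset N_1$ be the subgroup generated by the half twists.
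\end{dfn}

Both subgroups are normal in $N$. The braid group of $\Sigma^\circ$ modulo half twists is $H_1(\Sigma,\bZ)$, so $N_1/N_0$ is finitely generated and abelian. The group $N/N_1$ is the quotient of $\pi_1(S^\circ)$ by positive powers of all peripheral loops. This gives (b) and (c) of Theorem \ref{main:group}.

\begin{lem}\label{lem:compact}
The group $N$ is finitely presented. If it is residually finite, there is a finite \'etale covering $W'\to W$ whose smooth projective compactifications have as fundamental group a subgroup of finite index in $N$.
\end{lem}
\begin{proof}
Take a simple normal crossing compactification of $W$. Up to conjugacy, the boundary loops are the elements of the positive cones of finitely many local groups $\bZ^k$. The kernel of $\tau$ on each local group has finite index, and is generated by finitely many positive elements. So $N$ is finitely presented, and the local groups have finite images in it.

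If $N$ is residually finite, choose a normal subgroup $N'$ of finite index which meets these images trivially. Let $W'$ be the corresponding covering. Its boundary loops are exactly the boundary loops of $W$ which lie in $\ker\tau$. Compactifying $W'$ kills precisely these loops, so the resulting group is $N'$.
\end{proof}

We take the base point of $W$ over a point near $s_0$, with $P\cup\{z\}$ outside $\cT$ and with $\eps|_{\cT}=\chi$. This is possible because $e$ is a product of commutators in $\pi_1(\cT)$.

\begin{lem}\label{lem:killed}
The following mapping classes are represented by elements of $\pi_1(W)$ which are trivial in $N$:
\begin{enumerate}[label={\rm(\alph*)}]
\item $p$-th powers of half twists, and $T_c^2$ when $c$ bounds a disc in $\Sigma^\circ$ containing an odd number of points of $P$;
\item $T_c^2$ if $\eps(c)=-1$, and $T_c^p$ if $\eps(c)=1$, when $c\subset\Sigma^\circ\setminus P$ is isotopic in $\Sigma^\circ$ to a vanishing cycle as above or to a small circle around $z$;
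\item the multitwist $\kappa$ of \eqref{eq:kappa}.
\end{enumerate}
\end{lem}
\begin{proof}
Up to conjugation by a braid, the classes in (a) and (b) arise when some points collide, when some points tend to $z$, or when $\Sigma$ acquires a node away from $P$. So they are boundary loops, and we have seen that they lie in $\ker\tau$.

For (c), let $s$ tend to $s_0$ while $P$ tends to distinct points of $R$. This is a boundary loop. By \eqref{eq:PL}, and since $[e']=\pm[e]$, it acts by
\begin{equation}\label{eq:kact}
v\mapsto v+(u+u')[e]\langle[e],v\rangle .
\end{equation}
The intersection of a cycle $v$ with $e$ is a boundary in $\cT$. Hence $\langle[e],v\rangle$ lies in the right ideal of $A$ generated by $\varrho(I(\pi_1(Z)))$. Likewise $\langle v',[e]\rangle$ lies in the left ideal generated by this set, for every cycle $v'$ with dual coefficients. The product of these two pairings is zero. By Poincar\'e duality, $\kappa$ acts trivially.
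\end{proof}

\section{The Steinberg relations}\label{sec:st}
This section proves the following result.

\begin{thm}\label{thm:upper}
There is a surjection $\St_m(B)\to N_0$ whose composite with $\tau$ is the natural map to $\GL_m(B)/\{\pm1\}$.
\end{thm}

\subsection{Local symplectic groups}
Let $G$ be the subgroup of the braid group of $\Sigma^\circ$ generated by the half twists, modulo the relations in Lemma \ref{lem:killed}(a). It surjects onto $N_0$. For a disc $\Delta\subset\Sigma^\circ$ containing an odd number $2k+1\geq5$ of points of $P$, the space $V(\Delta)=H_1(\Delta\setminus P;\eps)$ is symplectic of dimension $2k$ over $\bF$. The next lemma is essentially known; compare \cite{Waj91} and \cite{QZ20}.

\begin{lem}\label{lem:braid}
\begin{enumerate}[label={\rm(\alph*)}]
\item The map from the braid group of $\Delta$ to $G$ factors through its surjection onto $\Sp(V(\Delta))$.
\item Take a spine of $\Sigma^\circ$ whose vertices are a given set of at least five marked points, and which has no loop edges. Then the half twists along its edges generate all half twists.
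\end{enumerate}
\end{lem}
\begin{proof}
(a) The image $\Gamma_k$ of the braid group in $\Sp_{2k}(\bZ)$ contains the subgroup of level $2$ \cite{AC79}. The kernel is generated by squares of twists about curves surrounding an odd number of points \cite[Theorem C]{BMP15}. Let $\sigma\in\Gamma_k$ be the transvection given by a half twist; it normally generates $\Gamma_k$. By the normal subgroup theorem and \cite{BMS67}, the normal closure of $\sigma^p$ is a congruence subgroup. Its closure contains the whole local factor of $\Gamma_k$ at each prime other than $p$, and at $p$ it is the subgroup of level $p$. So the quotient is $\Sp_{2k}(\bF)$.

(b) A maximal tree presents $\Sigma^\circ$ as a disc containing the marked points, with bands attached. The subgroup in question is generated by the braid group of the disc and the half twists along arcs which leave the disc just once, through a band. For a given band all these arcs are equivalent under braids in the disc, so we may use any one of them.

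The full braid group is generated by this subgroup and by one point-push through each band. Fix such a push, along a simple loop with at least two marked points on each side of it in the disc. We can choose the generating arcs through the bands to be disjoint from the loop. We can choose those in the disc to meet it only at the moving point. The push and its inverse either fix such an arc or turn it into an arc through the band. So the subgroup is normal, and it contains every half twist.
\end{proof}

Group $P$ into clusters of nine points, lying in small discs outside $\cT$. Choose a spine $\Theta$ of $\Sigma^\circ$ with these clusters as vertices. Since $n$ is large, we may assume that $\Theta$ has no cycle of length less than $100$.

From now on $F=\pi_1(\Sigma^\circ)$ and $\Lambda=\bF[F]$, with the involution $\bar g=g^{-1}$. The group $G$ acts on the right $\Lambda$-module $V_\Lambda=H_1(\Sigma^\circ\setminus P;\eps\otimes\Lambda)$. It preserves the skew-hermitian intersection form $\langle\cdot,\cdot\rangle$, which we take to be linear in the second variable. The boundary circles of the clusters are acyclic, so there is an orthogonal decomposition
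\[
V_\Lambda=V_0\perp V_1\perp\dots\perp V_4
\]
as follows.
\begin{itemize}
\item An arc $a$ between two clusters, avoiding the others, gives a class $v_a$. It is the boundary of a disc containing $a$ and the two clusters. The module $V_0$ is free on the classes of the edges of $\Theta$. If $a$ and $b$ meet only in one common end, then $\langle v_a,v_b\rangle\in\bF^*F$.
\item The space of each cluster is a sum of four hyperbolic planes over $\bF$. For $i\ge1$, the module $V_i$ is free on chosen symplectic bases of the $i$-th planes.
\end{itemize}
Let $\mathcal B$ be the set of $F$-translates of these basis vectors. Each $\alpha\in\mathcal B$ has a \emph{colour} $i\in\{0,\dots,4\}$. It also has a \emph{position}, which is an edge or a vertex of the universal covering $\widetilde\Theta$. We have $\langle\alpha,\alpha\rangle=0$.

A subtree of $\Theta$ with an odd number of vertices has a disc neighbourhood $\Delta$. By Lemma \ref{lem:braid} this gives a subgroup $\Sp(V(\Delta))\subset G$, which acts faithfully on $V_\Lambda$. Call an element \emph{local} if it lies in such a subgroup for a tree of diameter at most $10$. Two local elements either come from disjoint discs, and then commute, or lie in the group of a single larger tree. In the second case any identity between them can be checked on $V_\Lambda$. We use this principle repeatedly.

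\subsection{Root elements}
\begin{lem}\label{lem:root}
For $\alpha,\beta\in\mathcal B$ of different colours there are homomorphisms $x_{\alpha\beta}:(\Lambda,+)\to G$, with $x_{\beta\alpha}(\lambda)=x_{\alpha\beta}(\bar\lambda)$, which act by
\[
v\mapsto v+\alpha\lambda\langle\beta,v\rangle+\beta\bar\lambda\langle\alpha,v\rangle .
\]
Their images generate $G$. Two such elements commute if they involve four different colours. If $\alpha,\beta,\gamma$ have different colours and $\beta'$ has the colour of $\beta$, then
\begin{equation}\label{eq:comm}
[x_{\alpha\beta}(\lambda),x_{\beta'\gamma}(\mu)]=x_{\alpha\gamma}\big(\lambda\langle\beta,\beta'\rangle\mu\big).
\end{equation}
\end{lem}
\begin{proof}
We first construct $E(\alpha,\beta)=x_{\alpha\beta}(1)$. If the positions of $\alpha$ and $\beta$ are close, it is the local element with the stated action.

\medskip\noindent{\it Step 1: transport.}
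Let $i\ge1$, and let $y,y'$ be vertices of $\Theta$ at distance at most $3$. Let $s^i_{yy'}$ be the local involution which exchanges the vectors of colour $i$ at $y$ and at $y'$, along the short path, and fixes the other basis vectors. These involutions generate a group $S_i$ which permutes $\mathcal B$. The groups $S_1,\dots,S_4$ commute with one another.

Let $S_i(y)$ be generated by the exchanges between vertices at distance at most $2$ which are both different from $y$. For adjacent $y,y'$ we claim that
\begin{equation}\label{eq:stab}
s^i_{yy'}\,S_i(y)\,s^i_{yy'}=S_i(y').
\end{equation}
A generator of $S_i(y)$ is conjugated to an exchange at distance at most $3$ which does not involve $y'$. If the distance is $3$, one of the two intermediate vertices differs from $y'$, and the exchange is a product of shorter exchanges through that vertex. This gives one inclusion, and the other follows by symmetry.

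Let $\alpha$ have colour $i\ge1$. Let $\alpha_0$ be the corresponding vector at a vertex of the position of $\beta$. Define $E(\alpha,\beta)$ by conjugating $E(\alpha_0,\beta)$ by the successive exchanges along a path in $\widetilde\Theta$ from $\alpha_0$ to $\alpha$. Backtracking cancels, so the path does not matter. By \eqref{eq:stab}, $E(\alpha,\beta)$ commutes with $S_i(y)$, where $y$ is the vertex under $\alpha$. An exchange along an edge either lies in $S_i(y)$ or extends the path. Therefore
\begin{equation}\label{eq:equiv}
sE(\alpha,\beta)s^{-1}=E(s\alpha,s\beta)
\end{equation}
for $s\in S_i$. The other groups $S_j$ commute with $S_i$, so for them it suffices to check \eqref{eq:equiv} on $E(\alpha_0,\beta)$, where it is local. In the same way $E(\alpha,\beta)=E(\beta,\alpha)$ when both are defined. We use this equality as a definition when $\alpha$ has colour $0$. Also $E(\alpha g,\beta g)=E(\alpha,\beta)$ for $g\in F$.

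\medskip\noindent{\it Step 2: relations.}
Consider $E(\alpha,\beta)$ and $E(\beta',\gamma)$ as in the statement. By \eqref{eq:equiv} we can conjugate so that both become local. If $\alpha$ and $\gamma$ have nonzero colours, move them to $\beta$ and $\beta'$. If $\alpha$ has colour $0$, first move $\beta$ to $\alpha$, and then move $\gamma$ to the new position of $\beta'$. The case where $\gamma$ has colour $0$ is symmetric.

Put $x_{\alpha\beta}(g)=E(\alpha g,\beta)$ for $g\in F$. Then \eqref{eq:comm} for $\lambda,\mu\in F$ becomes a local matrix identity. The case of four colours is the same. Each $x_{\alpha\beta}(g)$ has order $p$. By \eqref{eq:comm} it is a commutator, through a third colour, of two elements which commute with every $x_{\alpha\beta}(g')$. So $x_{\alpha\beta}$ extends additively to $\Lambda$. The right side of \eqref{eq:comm} commutes with both entries of the commutator, so the relation extends to all $\lambda,\mu$.

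\medskip\noindent{\it Step 3: generation.}
By Lemma \ref{lem:braid}(b), $G$ is generated by the local groups. In such a group, $[E(\alpha,\beta),E(\alpha,\beta')]$ is a nontrivial transvection along $\alpha$ when $\beta,\beta'$ span a hyperbolic plane. Together with $E(\alpha,\beta)$, the transvections along $\alpha$ and $\beta$ give the transvection along $\alpha+\beta$. All these vectors span $V(\Delta)$, and their intersection graph is connected. So the transvections act irreducibly, and they generate $\Sp(V(\Delta))$ by \cite{McL67}.
\end{proof}

\subsection{The coefficient ring}
Let $\mathcal J$ be the set of $\lambda\in\Lambda$ such that all $x_{\alpha\beta}(\lambda)$ are trivial in $N$. By \eqref{eq:comm}, $\mathcal J$ is a two-sided ideal. The same relation shows that it suffices to test one pair $\alpha,\beta$ of nonzero colours.

For an arc $a$ between clusters, let $t_a\in G$ be the Dehn twist about the curve defining $v_a$. It acts by $v\mapsto v+v_a\langle v_a,v\rangle$.

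\begin{lem}\label{lem:extract}
If $t_a=t_{\tilde a}$ in $N$, then for all $v,v'\in V_0$,
\[
\langle v',v_{\tilde a}\rangle\langle v_{\tilde a},v\rangle-\langle v',v_a\rangle\langle v_a,v\rangle\in\mathcal J .
\]
\end{lem}
\begin{proof}
Let $G_0$ be generated by the $t_b$, where $b$ runs over the edges of $\Theta$. We first show that $t_a\in G_0$ for every arc $a$. The braid which exchanges the two clusters at the ends of an edge $b$ is local. It acts on $V_0$ as a transvection along $v_b$. So it is the product of a power of $t_b$ and a local element acting trivially on $V_0$. The second factor centralizes $G_0$, so this braid normalizes $G_0$.

By Lemma \ref{lem:braid}(b), applied with each cluster collapsed to a point, these braids generate all half twists of the collapsed configuration. The group of half twists is transitive on arcs. Indeed the full braid group is transitive, and the stabilizer of an arc surjects onto $H_1(\Sigma,\bZ)$. Hence $t_a\in G_0$.

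Fix $\alpha$ of colour $1$ and $\gamma$ of colour $2$. Let $\mathcal H$ be generated by the $x_{\beta\alpha}(\lambda)$ with $\beta$ of colour $0$. Then $G_0$ normalizes $\mathcal H$. To see this, note that $t_b$ commutes with $S_1$, so we may assume that $E(\beta,\alpha)$ is local. Its conjugate by $t_b^{\pm1}$ then lies in the group generated by $E(\beta,\alpha)$ and a local $E(v_bg,\alpha)$.

There is a homomorphism $\mathsf v:\mathcal H\to V_0$ with $\mathsf v(x_{\beta\alpha}(\lambda))=\beta\lambda$. It is read off from the action on the vector dual to $\alpha$, so it is $G_0$-equivariant. By \eqref{eq:comm}, for $\beta'$ of colour $0$ and $h\in\mathcal H$,
\[
[x_{\gamma\beta'}(1),h]=x_{\gamma\alpha}\big(\langle\beta',\mathsf v(h)\rangle\big).
\]
Apply this to $t_aht_a^{-1}$ and to $t_{\tilde a}ht_{\tilde a}^{-1}$, with $\mathsf v(h)=v$. These two elements are equal in $N$, and the lemma follows.
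\end{proof}

\begin{lem}\label{lem:J}
The ideal $\mathcal J$ contains the kernel of $\Lambda\to\bF[\pi_1(X)]\xrightarrow{\Psi}A\times A^{\op}$.
\end{lem}
\begin{proof}
Let $c$ be as in Lemma \ref{lem:killed}(b). After an isotopy in $\Sigma^\circ$, it avoids the cluster discs and has at least two clusters next to it on each side. Moving it across one more cluster changes $\eps(c)$, so both signs occur. Let $s=2$ or $s=p$ accordingly.

Choose an arc $a$ which crosses $c$ once. Choose arcs $b,b'$ which avoid $c$ and meet $a$ only at its first and last end respectively. Put $\tilde a=T_c^s(a)$. Then $t_{\tilde a}=t_a$ in $N$ by Lemma \ref{lem:killed}. For $v=v_b$ and $v'=v_{b'}$, the expression in Lemma \ref{lem:extract} is $c^{\pm s}-1$, up to units. Thus $c^2-1$ and $c^p-1$ lie in $\mathcal J$, and so does $c-1$. These loops normally generate the kernel of $F\to\pi_1(X)$. Hence $\mathcal J$ contains the kernel of $\Lambda\to\bF[\pi_1(X)]$.

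Modulo this kernel, $\kappa$ acts on $V_0$ by \eqref{eq:kact}. Let $g,g'$ belong to a standard generating set of $\pi_1(\cT)$, based on $e$. Choose arcs $a,a'$ which enter $\cT$ once and run along $g$ and $g'$ respectively. Choose an arc $b$ outside $\cT$ which meets $a$ only in one end. By Lemma \ref{lem:killed}(c), $t_{\kappa(a)}=t_a$ in $N$. Moreover $\langle v_{\kappa(a)},v_b\rangle=\langle v_a,v_b\rangle$ is a unit. Lemma \ref{lem:extract} gives
\[
\langle v_{a'},[e]\rangle\langle[e],v_a\rangle\in\mathcal J .
\]
Each of $a,a'$ crosses $e$ twice, with opposite signs, and $\eps|_\cT=\chi$. So, up to units on the left and on the right, this product is $(1-\chi(g')g')(1-\chi(g)g)$. These elements generate the same ideal as $I(\pi_1(Z))^2$. We conclude by Proposition \ref{prop:ring}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
By Lemma \ref{lem:J}, the elements $x_{\alpha\beta}(\lambda)\in N_0$ are defined for $\lambda\in A\times A^{\op}$. Since $x_{\alpha\beta}(\bar\lambda)=x_{\beta\alpha}(\lambda)$, those with $\lambda\in A=A\times0$ generate $N_0$.

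Write $V=V_\Lambda\otimes_\Lambda A=\bigoplus_{i=0}^4V_i^A$, and let $\alpha,\beta$ run over the chosen bases of $V_i$ and $V_j$. By Poincar\'e duality, each $A$-linear map $V_j^A\to V_i^A$ is uniquely of the form $\phi=\sum\alpha\lambda_{\alpha\beta}\langle\beta,\cdot\rangle$ with $\lambda_{\alpha\beta}\in A$. For $i\neq j$ put
\[
\mathsf x_{ij}(\phi)=\prod_{\alpha,\beta}x_{\alpha\beta}(\lambda_{\alpha\beta}).
\]

We have $A\bar A=\bar AA=0$. So \eqref{eq:comm} shows that the factors of $\mathsf x_{ij}$ commute with those of $\mathsf x_{il}$ and of $\mathsf x_{lj}$, for a third colour $l$. They also commute among themselves, since each is a commutator of such factors. Thus $\mathsf x_{ij}$ is well defined and additive. It acts on $V$ as $1+\phi$. By Lemma \ref{lem:root}, the $\mathsf x_{ij}$ satisfy all the Steinberg relations for this decomposition of $V$ into five blocks.

For a ring with a complete family of at least four full orthogonal idempotents, merging two of them does not change the Steinberg group \cite[Proposition 1]{Vor21}. Our blocks are nonzero and free, so the Steinberg group of the decomposition is $\St_m(B)$.
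\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

\subsection{Residual finiteness}
\begin{proposition}\label{prop:RF}
The kernel $K$ of $\St_m(B)\to N_0$ is finite and central, and $N$ is residually finite.
\end{proposition}
\begin{proof}
Let $\widetilde K\subset\St_m(B)$ be the inverse image of $\{\pm1\}$. By Theorem \ref{thm:St} it is a torsion group contained in the second centre. Since $\St_m(B)$ is perfect, $\widetilde K$ is central. By Theorem \ref{thm:upper}, $K\subset\widetilde K$. As $\St_m(B)$ is centrally closed, it is the universal central extension of $N_0$, and $K=H_2(N_0,\bZ)$.

Since $N_0$ is perfect, the Hochschild--Serre spectral sequence gives an exact sequence
\[
H_3(N/N_0,\bZ)\to K_N\to H_2(N,\bZ),
\]
where $K_N$ is the group of coinvariants. Both outer groups are finitely generated, hence so is $K_N$.

The action of $N$ on $\St_m(B)$ lifts conjugation by matrices in $\GL_m(B)$. It is therefore trivial on $K_2(B)$, which has index two in $\widetilde K$. As $N$ is finitely generated, it follows that the kernel of $K\to K_N$ is finitely generated. So $K$ is a finitely generated abelian torsion group, and it is finite. By Theorem \ref{thm:St}, $N_0$ is residually finite. It is also finitely generated.

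Finally, let a group have a finitely generated, residually finite normal subgroup. If the quotient is residually finite and good in the sense of Serre, then the group is residually finite \cite[I, \S2.6]{Ser97}, \cite{GJZ08}. Finitely generated abelian groups and orbifold curve groups are residually finite and good. Apply this first to $N_0\subset N_1$, and then to $N_1\subset N$.
\end{proof}

\subsection{An infinite chain of compact subvarieties}
By Lemma \ref{lem:compact} and Proposition \ref{prop:RF}, we obtain a covering $W'\to W$ and a smooth projective compactification $\overline W$ of $W'$ such that $\pi_1(\overline W)$ has finite index in $N$. We choose $\overline W$ so that $(s,P,\eps)\mapsto(s,P)$ extends to a morphism
\[
\varpi:\overline W\to\Sym^n(\Sigma/S)
\]
to the relative symmetric product.

Let $C_j$ be the components of $Z^\natural\subset\Sigma_1$. Fix a divisor $3x_0+\sum Q_j$ of degree $n$ on $Z^\natural$, where $Q_j$ is an effective divisor on $C_j$ of degree greater than $2g(C_j)$. Let $\mathcal K\subset\Sym^nZ^\natural$ be the fibre through this divisor of the sum map to $\Alb(X')$. Put $\mathcal Z=\varpi^{-1}(\mathcal K)$.

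\begin{lem}\label{lem:finite}
The normalization of each irreducible component of $\mathcal Z$ has finite fundamental group image in $N$.
\end{lem}
\begin{proof}
Let $\Pi\subset N$ be this image; it is finitely generated. On a smooth dense Zariski open subset of the component, a fixed number of points lies at each node of $\Sigma_1$, and the other points lie in its smooth locus. The group $\Pi$ is generated by finitely many loops in this subset. Push them slightly into $W'$.

The monodromies of these loops are then supported in one subsurface $\Sigma_\flat$ of a nearby fibre. It is a disjoint union of annuli at the nodes and of pieces close to compact parts of the $C_j$. On each component of $\Sigma_\flat$, the local system $\varrho$ has finite monodromy.

A homeomorphism supported in $\Sigma_\flat$ acts on $V$ through its variation. The variation is determined by its values on finitely many arcs. Each value comes from the first homology of a finite covering of a component of $\Sigma_\flat\setminus P$, with coefficients in $\bF$ twisted by $\eps$. So there are only finitely many possible variations, and $\tau(\Pi)$ is finite.

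The image of $\Pi$ in $N/N_1$ lies in the finite cyclic group generated by the loop around $s_1$. By Lemma \ref{lem:killed}(b), a multiple of each vanishing class is zero in $N_1/N_0$. Hence the sum map $N_1/N_0\to H_1(X',\bQ)$ has finite kernel. As $\mathcal Z$ maps to a point of $\Alb(X')$, the image of $\Pi$ in $N/N_0$ is finite.

So a subgroup of finite index in $\Pi$ lies in $N_0\cap\ker\tau=\widetilde K/K$. This is an abelian torsion group, and therefore $\Pi$ is finite.
\end{proof}

\begin{lem}\label{lem:infinite}
Some connected component of $\mathcal Z$ has infinite fundamental group image in $N$.
\end{lem}
\begin{proof}
Take a neighbourhood of $\mathcal Z$ which deformation retracts to it. By properness it contains $\varpi^{-1}(\Omega)$ for some neighbourhood $\Omega$ of $\mathcal K$.

Let $x$ move along a loop $\gamma$ in the commutator subgroup of $\pi_1(Z^\natural,x_0)$. While $x$ lies on $C_j$, move $Q_j$ so that the class of $3x+Q_j$ in ${\rm Pic}(C_j)$ stays constant. This is possible because the Abel--Jacobi map is a projective bundle in this degree. The loop $\gamma$ crosses each node equally often in both directions. So each $Q_j$ returns to its original linear system, within which we move it back to its starting position. We obtain a loop in $\mathcal K$.

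Approximate this loop in a fixed nearby smooth fibre, keeping the points distinct. Replace $3x$ by three points in a very small moving disc $\Delta$. The resulting braids lie over $\Omega$ and preserve $\Delta$. They generate a group which, through $\gamma\mapsto\varrho(\gamma)$, surjects onto the infinite perfect group $\EL_8(B)$.

A subgroup of finite index lifts to $W'$. It acts on the summand $V(\Delta)\otimes A$ of $V$ by operators $g\otimes\varrho(\gamma)$, with $g$ in the finite group $\Sp(V(\Delta))$. So its image under $\tau$ is infinite.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{main:group}]
By Lemmas \ref{lem:finite} and \ref{lem:infinite}, some connected component of the inverse image of $\mathcal Z$ in the universal covering of $\overline W$ is non-compact, while all its irreducible components are compact. Its stabilizer has finitely many orbits of components, and finitely many orbits of pairs of components which meet.

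Choose a common point for one pair in each orbit, and take all translates of these points. In one component from each orbit, choose a connected curve through the finitely many chosen points lying on it. The translates of these curves form a connected non-compact set. A nodal model $Z$ of its image in $\overline W$ has infinite fundamental group image, and each component of $Z$ has finite image.

Embed $Z$ in $\overline W\times\bP^3$. Let $Y$ be a general complete intersection surface of large degree containing $Z$. It is smooth \cite{KA79}, and $\pi_1(Y)=\pi_1(\overline W)$ by the Lefschetz theorem. This group has finite index in $N$. Both theorems now follow from Proposition \ref{prop:RF} and the description of $N/N_0$ in \S\ref{sec:conf}.
\end{proof}

\end{document}
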